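# A proof of disorder-induced superfluidity in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weak random potential turns an insulator of attractive hard-core bosons on the square lattice into a superfluid. Let the hopping be 1 and the site energies be independent and uniform in $[-\Delta,\Delta]$. Suppose that the attraction exceeds the clean threshold $|V|=2$ by at most a fixed fraction, smaller than one, of $\Delta^2\ln(1/\Delta)/12\pi$. Then, at every sufficiently small fixed $\Delta$, the disorder-averaged condensate density and superfluid stiffness of the ground state remain positive in the thermodynamic limit. The coefficient $1/12\pi$ is sharp for a condensate density of order one.

## I. Introduction

A random potential usually works against superfluidity [1]. Dang, Boninsegni and Pollet [2] found an exception in Monte Carlo simulations of attractive hard-core bosons on lattices of up to $96\times96$ sites. Their clean system is an insulator, and disorder makes it superfluid. The classical counterpart of this effect is ordering perpendicular to a random field [3]. It was proved for the XY model by Crawford, and by Crawford and Ruszel [4].

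Much less has been proved for quantum systems. Disorder is known to round the density jump in two dimensions [5], and superfluidity in a random potential has been established in a Gross–Pitaevskii limit [6]. The reflection-positivity proof of condensation [7] does not allow a random potential. Two recent preprints go beyond that method. One obtains condensation in the clean, dilute, three-dimensional hard-sphere gas [8]. The other obtains Néel order in the Hubbard model and, in three or more dimensions, allows slightly nonuniform couplings [9]. In both, order is already present in the clean system.

Here we prove the effect reported in Ref. [2], for the same Hamiltonian at weak disorder, and determine how much attraction the disorder can overcome. We know of no earlier proof of condensation or superfluidity in the thermodynamic limit for short-range interacting bosons with independent random site energies.

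The proof has three stages. The disorder first generates a repulsion that outweighs the excess attraction. This allows us to find, among the world lines, a network on which currents can be changed at little cost. We then send one additional world line through the network along a random route.

## II. Model

On the periodic $L\times L$ lattice, consider hard-core bosons with

$$H=-\sum_{\langle xy\rangle}(a_x^\dagger a_y+\mathrm{h.c.})-|V|\sum_{\langle xy\rangle}n_xn_y+\sum_x(\delta_x-\mu)n_x .$$

The $\delta_x$ are independent and uniform in $[-\Delta,\Delta]$. We take $\mu=-2|V|$, which gives half filling on average. Put $\varepsilon=|V|-2$ and $\sigma_x=2n_x-1$. Let $P_b=P_{xy}$ exchange the two sites of the bond $b=\langle xy\rangle$. Then

$$H=\sum_b(1-P_b)+W,\qquad W=\frac\varepsilon4\sum_b(1-\sigma_x\sigma_y)+\sum_x\delta_xn_x.\tag{1}$$

For $\Delta>0$ the ground state $\psi$ is almost surely unique, and it is positive in its particle-number sector. Let $E_0(\theta)$ be the ground energy with a boundary twist $\theta$, and write $E_0=E_0(0)$. The condensate density and the stiffness are

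$$n_0=L^{-4}\sum_{x,y}G(x,y),\qquad \Upsilon=E_0''(0),$$

where $G(x,y)=\langle\psi|a_x^\dagger a_y|\psi\rangle\ge0$.

If $\Delta=0$ and $\varepsilon>0$, Eq. (1) shows that the ground space is spanned by the empty and the full lattice. Neither has a condensate or a stiffness.

## III. Methodology

Place marks on each bond at rate 1 in imaginary time, and exchange the contents of the two sites at every mark. We call this *free stirring*. The trajectory of one content is a *line*, and each line carries a particle or a hole.

On a long time interval, weight free stirring by $\exp[-\int(W-E_0)dt]$ and by $\psi$ at both ends. This gives the ground-state path measure $\mathbb P$, as in Ref. [10]. It is stationary and reversible, and in the configuration $\mathbf n$ marks occur at rate $r_b=\psi(P_b\mathbf n)/\psi(\mathbf n)$. If a particle is created at $x$ and one is destroyed at $y$ at the same time, the total weight becomes $G(x,y)$.

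Let $\mathcal W_T$ be the total horizontal displacement of the particles during $[0,T]$, divided by $L$. Second-order perturbation theory in $\theta$ gives

$$\operatorname{Var}\mathcal W_T\le T,\qquad \Upsilon=\lim_{T\to\infty}T^{-1}\operatorname{Var}\mathcal W_T.\tag{2}$$

We use three known tools.

**(T1) Entropy of jump processes [11].** Put $\Phi(q|r)=q\ln(q/r)-q+r$. If a path law $\mathbb Q$ has mark intensities $q_b$, then $\mathbb E_{\mathbb Q}\int\sum_b\Phi(q_b|r_b)dt\le\operatorname{Ent}(\mathbb Q|\mathbb P)$. Suppose some lines are tagged using the past, and are possibly stopped later. The mean relative entropy of their subsequent motion, with respect to free stirring, is at most $\mathbb E_{\mathbb Q}\int\sum\Phi(q_b|1)dt$. This sum runs over the bonds touching a tagged line.

**(T2) Moving particle lemma [12].** Consider a Bernoulli product measure with uniformly bounded fields. For a self-avoiding path of length $d$ from $x$ to $y$,
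$$\mathbb E(P_{xy}f-f)^2\le Cd\sum_{b\in\text{path}}\mathbb E(P_bf-f)^2 .$$

**(T3) Heat kernel bounds [13].** Under free stirring on $\mathbb Z^2$, $n$ labelled lines perform a random walk on a graph roughly isometric to $\mathbb Z^{2n}$. The parabolic Harnack inequality therefore holds. For $t\ge1$, the kernel at distance $d$ is at most $C_nt^{-n}e^{-d/(C_n\sqrt t)}$, and it is at least $c_nt^{-n}$ if $d=O(\sqrt t)$. Starting points at distance $o(\sqrt t)$ give laws at total variation distance $o(1)$.

Averaging over unpredictable routes comes from Refs. [14,15]. Ref. [8] combines it with frozen trajectories and a second-moment bound for bosons, and we follow that general strategy. Our detours use Lipschitz percolation [16].

The proof has four large constants $K,M,\Lambda,N$, chosen in this order. We then take $\Delta$ small, and finally $L$ large. Constants $C,c$ depend at most on the number $\alpha$ in the theorem, while $C_*$ may also depend on $K,M,\Lambda,N$. Unless stated otherwise, $o(1)$ refers to $\Delta\to0$, uniformly in large $L$. Lattice distances are in the maximum norm, and $\operatorname{Av}$ denotes a uniform average.

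## IV. Results

Set
$$\lambda=\frac{\Delta^2\ln(1/\Delta)}{12\pi}.$$

**Theorem.** *(a) For every $\alpha\in(0,1)$ there are $c_\alpha,\Delta_\alpha>0$ such that, if $0<\Delta<\Delta_\alpha$ and $0\le|V|-2\le\alpha\lambda$, the disorder averages satisfy*
$$\liminf_{L\to\infty}\mathbb E\,n_0\ge c_\alpha,\qquad \liminf_{L\to\infty}\mathbb E\,\Upsilon\ge c_\alpha\lambda .$$

*(b) If $|V|-2\ge\alpha\lambda$ with fixed $\alpha>1$, then $\lim_{\Delta\to0}\limsup_{L\to\infty}\mathbb E\,n_0=0$.*

We assume the hypothesis of (a) until the proof of (b) at the end.

### A. Disorder generates a repulsion

Let $\mathcal L=\ln(1/\Delta)$ and $\xi=\lceil\Delta^{-1}\mathcal L^{-3/4}\rceil$. Let $R$ be the power of two with $K\le R\sqrt\lambda<2K$. Write $B_r$ for the square of radius $r$ about a given base point.

Regard $B_{30R}$ as a torus, solve $(-\nabla^2+\xi^{-2})\varphi=\delta$ on it, and put $g_{xy}=\varphi_x-\varphi_y$. Since $\mathbb E\delta_x^2=\Delta^2/3$ and $R\gg\xi$, Fourier transformation gives

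$$\mathbb Eg_b^2=\frac{\Delta^2}{6}\int_{|k|<1}\frac{d^2k}{(2\pi)^2}\frac{k^2}{(k^2+\xi^{-2})^2}+O(\Delta^2)=\lambda+O(\Delta^2\ln\mathcal L).$$

It also gives $\mathbb E\varphi_x^2\le C\Delta^2\xi^2$ and $\sum_{b'}\operatorname{Cov}(g_b,g_{b'})^2\le C\Delta^4\xi^2$.

Tile the plane by cells of side $\xi$. Call the base point *good* if, in $B_{30R}$,

$$\max|\varphi|+\xi^{-2}\sum_x|\varphi_x|+\sum_{\text{cells }Q}\Big|\sum_{b\subset Q}(g_b^2-\lambda)\Big|\le\mathcal L^{-1/5},\qquad \sum_bg_b^4\le\mathcal L^{1/10}\lambda^2R^2.\tag{3}$$

This event has probability $1-o(1)$. For the maximum, use Hoeffding's inequality and a union bound. For the other terms, use Markov's inequality with $\mathbb Eg_b^4\le C\lambda^2$ and $\operatorname{Var}\sum_{b\subset Q}g_b^2\le C\Delta^4\xi^4$.

Fix a good base point. With $g=g_{xy}$, introduce the deformed exchange operator familiar from kink states [17]:

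$$h_{xy}=e^gn_x(1-n_y)+e^{-g}n_y(1-n_x)-a_x^\dagger a_y-a_y^\dagger a_x .$$

On the two sites it is nonnegative and of rank one. Moreover,

$$h_{xy}=1-P_{xy}+g(n_x-n_y)+\frac{g^2}4(1-\sigma_x\sigma_y)+O(|g|^3),\qquad 1-P_{xy}\le2h_{xy}+Cg^2.\tag{4}$$

Writing a wave function as $e^{-\sum\varphi_xn_x}f$ and applying (T2), we obtain in every state

$$\langle h_{xy}\rangle\le Cd\sum_{b\in\text{path}}\langle h_b\rangle.\tag{5}$$

The same holds for $1-P$ in place of $h$.

For an arbitrary state, possibly mixed, define $c_b=\langle\sigma_x\sigma_y\rangle$ and

$$\mathcal K(Q)=\sum_{b\subset Q}\langle1-P_b\rangle,\qquad \mathcal E(r)=\sum_{b\cap B_r\ne\emptyset}\big(\langle h_b\rangle+\lambda|c_b|\big).$$

Equations (3) and (4) give $\sum g_b^2\le CK^2$ and $\mathcal K(B_r)\le2\mathcal E(r)+CK^2$.

Let $m_Q=\operatorname{Av}_{x\in Q}\sigma_x$. For any square $Q$,

$$\sum_{b\subset Q}\big|c_b-\langle m_Q^2\rangle\big|^2\le C\big(|Q|\,\mathcal K(Q)+1\big).\tag{6}$$

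Indeed, for four distinct sites, conjugation by $P_{xu}P_{yv}$ gives $|\langle\sigma_x\sigma_y-\sigma_u\sigma_v\rangle|^2\le C\langle2-P_{xu}-P_{yv}\rangle$. Average over $u,v\in Q$, and use $\operatorname{Av}_{x,u\in Q}\langle1-P_{xu}\rangle\le C\mathcal K(Q)$, which follows from (5).

**Lemma 1.** *For $10R\le r\le20R$ there is an operator $H_{\rm out}$, acting outside $B_r$, such that uniformly over states*
$$\langle H\rangle=\langle H_{\rm out}\rangle+\sum_{b\cap B_r\neq\emptyset}\Big(\langle h_b\rangle+\frac{\lambda-\varepsilon}4|c_b|\Big)+o(1)\big(1+\mathcal E(r)\big).$$

*Proof.* Substitute the equation for $\varphi$ into (1), sum by parts, and use (3) and (4). Up to $o(1)$ and terms outside $B_r$, each bond contributes $\langle h_b\rangle+(g_b^2-\varepsilon)c_b/4$.

On each cell contained in $B_r$, make three replacements. Replace $c_b$ by $\langle m_Q^2\rangle\ge0$, then $g_b^2$ by $\lambda$, and then $\langle m_Q^2\rangle$ by $|c_b|$. Only $O(R\xi)$ bonds lie in no such cell. By (3), (6) and the Cauchy–Schwarz inequality, the total error is at most
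$$o(1)+C\mathcal L^{1/20}\lambda R\big(\xi^2\mathcal K(B_r)+R\xi\big)^{1/2}.$$
This is $o(1)(1+\mathcal E(r))$, because $\xi/R=O(\mathcal L^{-1/4})$. ∎

### B. A local energy bound

Let $\Gamma\ge0$ be the largest decrease of $\langle H\rangle$ that a quantum channel acting in $B_{20R}$ can produce in the given state.

**Lemma 2.** *At a good base point, every state satisfies $\mathcal E(10R)\le C(\ln^2K+\Gamma)$.*

It will matter that $\ln^2K\ll K$, since this excludes empty or full walls crossing the square.

*Proof.* Take $r\ge10R$ and $R/\ln^3R\le\rho\le R$ with $r+\rho\le20R$. For a small constant $c$, put
$$w=\lfloor c\rho/\ln K\rfloor,\qquad p=\lfloor\sqrt w\rfloor,\qquad Y=\frac w\rho\,\mathcal E(r+\rho)+\frac Rw .$$
We construct a channel on a square $D=B_{r'}$ whose output has $\mathcal E(r')\le CY\ln K$.

*Choice of the square.* Let $\partial$ be the cycle of sites at distance $r'+1$ from the base point. By (5) and averaging over $r'\in[r,r+\rho/2]$, we can arrange that

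$$\sum_{y\in\partial}\Big(p^{-2}\sum_{0<|x-y|\le4p}\langle h_{xy}\rangle+p^{-1}\sum_{\substack{x\in\partial\\0<|x-y|\le4p}}\langle h_{xy}\rangle\Big)+w\sum_{b\subset\partial}\big(\langle h_b\rangle+\lambda|c_b|\big)\le CY.\tag{7}$$

*Measurement.* Let $\vec\sigma_x$ be the Pauli vector whose third component is $\sigma_x$. Measure every site of $D$ with the operators $(1+\vec\omega_x\cdot\vec\sigma_x)\,d\omega_x/4\pi$, where $\vec\omega_x\in S^2$. In products over distinct sites, $3\vec\omega_x$ has the same expectations as $\vec\sigma_x$. Let $\vec s_y$ be the Bloch vector of $y\in\partial$ conditional on the outcomes. We first show that this conditional state is nearly pure.

Choose $p^2$ sites $x\in D$ within distance $4p$ of $y$. With $g=g_{xy}$, define the four-vectors
$$X_x=(\cosh g+3\omega_x^3\sinh g,\ 3\omega_x^1,\ 3\omega_x^2,\ \sinh g+3\omega_x^3\cosh g),$$
and let $X=(X^0,\vec X)$ be their average. Write $[\cdot,\cdot]$ for the Minkowski product of signature $(+,-,-,-)$. The operators corresponding to $[X_x,(1,\vec s_y)]$ and, for $x\neq x'$, to $[X_x,X_{x'}]$ are $2h_{xy}$ and $2h_{xx'}$. Now
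$$|\vec X-X^0\vec s_y|^2+(X^0)^2(1-|\vec s_y|^2)=2X^0[X,(1,\vec s_y)]-[X,X].$$
Take expectations and expand the right side in pairs $x,x'$. The diagonal terms total $O(p^{-2})$. In the others, $h_{xx'}\ge0$, and the bounded operator corresponding to $X^0_{x'}$ commutes with $h_{xy}\ge0$. Since $X^0\ge1/2$, we get $\mathbb E(1-|\vec s_y|)\le Cp^{-2}+C\operatorname{Av}_x\langle h_{xy}\rangle$. Hence

$$\sum_{y\in\partial}\mathbb E(1-|\vec s_y|)\le CY.\tag{8}$$

*Boundary data.* For $u\in S^2$, let $|u;x\rangle$ be the normalization of $e^{-\varphi_xn_x}|u\rangle$, where $|u\rangle$ has Bloch vector $u$. In the product $|u;x\rangle|u';y\rangle$, the expectation of $h_{xy}$ lies between $c|u-u'|^2$ and $C|u-u'|^2$.

Choose $u_y$ so that $|u_y;y\rangle$ is the leading eigenvector of the conditional state at $y$. Projecting onto two such eigenvectors gives, for $x,y\in\partial$,
$$|u_x-u_y|^2\le C\big(\langle h_{xy}\rangle_{\rm cond}+2-|\vec s_x|-|\vec s_y|\big),$$
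$$(u_y^3)^2\le\langle\sigma_x\sigma_y\rangle_{\rm cond}+C|u_x-u_y|+C(2-|\vec s_x|-|\vec s_y|)^{1/2}+o(1).$$
Let $\bar u$ be the running average of $u$ over $2p+1$ consecutive sites of $\partial$. These inequalities, with (7), (8), $Y\geq1$ and $\lambda R^2\le4K^2$, imply

$$\mathbb E\sum_{\partial}\big(|u-\bar u|^2+w|\nabla\bar u|^2+\lambda w(u^3)^2\big)\le CY.\tag{9}$$

*Extension.* Set $v=u$ on $\partial$. Inside $D$, interpolate radially and linearly from $\bar u$ to $(1,0,0)$ across a layer of width $w$, and keep $v=(1,0,0)$ farther in. Then $|v|\le1$, and (9) gives $\mathbb E\sum(|\nabla v|^2+\lambda(v^3)^2)\le CY$.

We return to the sphere by a variant of the averaged projection of Ref. [18]. Choose $z$ uniformly in the slab $|z_\perp|\le1/4$, $|z^3|\le1/K$. Let $F_z(v)$ be the point where the ray from $z$ through $v$ meets $S^2$. This map fixes $S^2$ and satisfies
$$|F_z(v)-F_z(v')|\le\frac{C|v-v'|}{|v-z|},\qquad |F_z(v)^3|\le\frac{C(|v^3|+1/K)}{|v-z|},\qquad \mathbb E_z|v-z|^{-2}\le C\ln K .$$
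Prepare each $x\in D$ in the state $|F_z(v_x);x\rangle$. Using (8) for the bonds that leave $D$, we find that the output has $\mathcal E(r')\le CY\ln K$.

*Iteration.* Apply Lemma 1 before and after the channel. Since $\lambda-\varepsilon\ge(1-\alpha)\lambda$, a small enough $c$ in the definition of $w$ gives
$$\mathcal E(r)\le\tfrac12\mathcal E(r+\rho)+C(R/\rho)\ln^2K+C\Gamma .$$
Iterate with $\rho=R/i^2$ for $1\le i\le10\ln R$, and use $\mathcal E\le CR^2$ at the last step. ∎

### C. Mixing of a few lines

Take $M$ to be a power of two and set
$$\ell=R/M,\qquad \tau=\ell^2,\qquad t_0=\ell^{1.9}.$$
Let $\ell_0$ be a power of two within a factor two of $\ell^{0.6}$.

Let a set $U$ of $n$ sites, of diameter at most $\ell_0$, evolve by free stirring for time $t_0$. Condition on the evolution $(U_t)$ of the unlabelled set. The marks $\chi$ between two lines of the set are then still Poisson. Let $\mathsf K(\zeta,\zeta')$ be the conditional probability that a $k$-subset $\zeta\subset U$ is carried onto the $k$-subset $\zeta'\subset U_{t_0}$.

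**Lemma 3.** *For large fixed $n$, uniformly in $U$,*
$$\mathbb E\max_{k,\zeta,\zeta'}\Big|\binom nk\mathsf K(\zeta,\zeta')-1\Big|\le Ce^{-cn}+o(1).$$

*Proof.* Generate the exchanges from rate-2 clocks and fair coins. Put $T_i=\ell^{1.3+0.6i/n^2}$ for $0\le i\le n^2$. In round $i\geq1$, designate the first ring between two of our lines during $[\sqrt{T_{i-1}T_i},T_i]$, if there is one.

Condition on the past at time $T_{i-1}$. With probability $1-o(1)$ the diameter is then at most $\sqrt{T_{i-1}}\ln\ell$. Let $A$ be the time that a pair spends adjacent during the round, summed over pairs. We apply (T3) to at most four lines, so the following constants are absolute.

A given pair is adjacent at time $t$ with probability of order $1/t$. It is adjacent at both $t$ and $t'>t$ with probability at most $C/[t(1+t'-t)]$. For two different pairs the corresponding bound is $C/(tt')$. This is immediate if $t'\ge2t$. Otherwise, note that prescribed values of both separations at time $t$ have probability at most $C/t^2$, and that the transition kernel of one separation is doubly stochastic.

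Integration gives $\mathbb EA\ge c\ln\ell$ and $\mathbb EA^2\le C\ln^2\ell$. By the Paley–Zygmund inequality, a ring is designated with probability at least $c$. By the last statement of (T3), its pair is uniformly distributed up to an error $o(1)$.

Use labels that ignore the designated coins. Averaging over those coins gives a product $\Pi$ of projections $(1+P)/2$, where $P$ transposes two labels. Functions on $k$-subsets split into irreducible components of spin $n/2-j$ and dimension $d_j\le n^j$. On component $j$, the average of $(1-P)/2$ over pairs equals $j(n-j+1)/[n(n-1)]\ge j/2n$, as in Ref. [19]. After $n^2$ rounds, therefore,
$$\mathbb E\|\Pi_j\|^2\le d_je^{-cjn}+o(1).$$
The projection of a point mass onto component $j$ has squared norm $d_j/\binom nk$. The relative error of every entry is thus at most $\sum_{j\ge1}d_j\|\Pi_j\|$, whose expectation obeys the stated bound. Averaging over the remaining randomness preserves the bound. ∎

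### D. A network of world lines

Let $\nu=\lfloor L/R\rfloor$. The *column* $(i,y)\in\mathbb Z_\nu^2$ has base point $(\lfloor iL/\nu\rfloor,\lfloor yL/\nu\rfloor)$, and it is good if that point is good. Form a graph with vertices $(i,y,k)$, $k\in\mathbb Z$. Join $(i,y,k)$ to $(i+1,y',k')$ whenever $|y-y'|,|k-k'|\le1$. *Level* $k$ means time $k\tau$.

Each vertex carries a *hub* at its level. The hub has an anchor, chosen uniformly in the $R\times R$ square with corner at the base point. Each edge carries a *chain* of nodes $0,\dots,M$, whose ends are the two hubs. Their anchors are equally spaced on a segment and rounded to lattice sites. Interior even nodes lie at level $\max(k,k')$, and odd nodes lie one level higher. A chain therefore zigzags in time.

Each node has a *window*, chosen uniformly among the squares of side $\ell_0$ that tile the $\ell\times\ell$ square at its anchor. Two consecutive nodes form a *link*. A line is *eligible* for a link if, between the two levels:

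1. it runs from the lower window to the upper window and stays within $10\ell$ of the lower anchor;
2. it is in no window when it crosses an intermediate level;
3. the integral of $\delta$ along it has modulus at most $\Lambda$.

Put $Z=c_0\ell_0^4/\ell^2$, with a small absolute constant $c_0$. Note that $Z\to\infty$. Suppose that neither window overlaps another window of its level, and that at least $Z$ lines are eligible. We then choose $N$ of them uniformly, and call their stretches between the two levels *wires*.

All these choices use independent auxiliary randomness. For every mark configuration,

$$\Pr(\text{a given line is a wire of a given link})\le(\ell_0/\ell)^4N/Z=C_*\ell^{-2}.\tag{10}$$

If all links at a node have wires, their endpoints in its window form a set $U$ of $n=2N$ or $18N$ sites. Continue these lines for time $t_0$, forward at odd nodes and backward at even nodes. We call the continuations *node lines*.

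Given their unlabelled evolution, let $\mathcal G$ be the set of internal mark configurations $\chi$ for which every node line has $|\int\delta|\le n^{-2}$. The node is *good* if its lines stay within $\ell$ of the window, its actual $\chi$ belongs to $\mathcal G$, and Poisson $\chi$ satisfies

$$\Big|\binom nk\Pr(\chi\in\mathcal G,\ \zeta\to\zeta')-1\Big|\le\frac2n\quad\text{for all }k,\zeta,\zeta'.\tag{11}$$

A vertex is *sound* if two conditions hold. First, its hub and all interior nodes of its 18 chains are good. Second, the total time $t$ that wires of these chains spend adjacent to other wires satisfies $\varepsilon t\le1/N$. Soundness does not depend on the occupations.

Put $a=1/(4\Lambda)$. For $s=0,1,2$, a sound vertex is *$s$-open* if the wires of each link in its chains carry between $aN+s$ and $(1-a)N-s$ particles.

**Lemma 4.** *Given $\eta>0$, one can choose $K,M,\Lambda,N$ so that the following holds for small $\Delta$. For fixed disorder and every finite set $S$ of vertices in good columns,*
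$$\Pr(\text{no vertex of }S\text{ is 2-open})\le\eta^{|S|}.$$

*Proof.* **Reduction.** Fix a small $\eta_1$. Call a vertex unfavourable if, given the entire path, it fails to be 2-open with probability greater than $\eta_1$. Given the path, these failures have bounded range of dependence. It suffices to prove
$$\mathbb P(\text{all vertices of }S\text{ are unfavourable})\le\eta_1^{|S|},$$
since the probability in the lemma is then at most $2^{|S|}\eta_1^{|S|/2}+\eta_1^{|S|/C}$.

Suppose this fails, and let $\mathbb Q$ be $\mathbb P$ conditioned on the displayed event. Then $\operatorname{Ent}(\mathbb Q|\mathbb P)\le|S|\ln(1/\eta_1)$. We shall find a vertex of $S$ whose failure probability under $\mathbb Q$ is below $\eta_1$, which is a contradiction.

**Local entropy.** Let $q_b$ and $\hat q_b$ be the forward and backward intensities under $\mathbb Q$. Let $\Psi_t$ be the square root of the occupation law at time $t$. Then
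$$\int\langle\Psi_t|H-E_0|\Psi_t\rangle\,dt\le\operatorname{Ent}(\mathbb Q|\mathbb P).$$
To see this, take $f_t>0$ and $F_t=(H-E_0)f_t/f_t$. The lowest eigenvalue of $H-E_0-F_t$ in the sector of $\psi$ is zero, so $\mathbb E_{\mathbb P}e^{\int F_t}\le1$. Apply the entropy inequality and let $f_t\downarrow\Psi_t$.

The energy gains of channels on separated squares add. Hence the sum of $\Gamma$ over columns is at most $C\langle H-E_0\rangle$. Together with (T1), this gives a vertex of $S$, at some level $k$, for which
$$\int_{|t-k\tau|\le3\tau}\Big(\Gamma(\Psi_t)+\sum_{b\subset B_{10R}}\mathbb E\big[\Phi(q_b|r_b)+\Phi(\hat q_b|r_b)\big]\Big)dt\le\beta:=C\ln(1/\eta_1).$$
We work at this vertex. Expectations now refer to $\mathbb Q$ and the auxiliary choices.

We have $\Phi(q|1)=\Phi(q|r)+q\ln r+1-r$. The integrated terms $q_b\ln r_b$ and $\hat q_b\ln r_b$ cancel in expectation, because $\ln r_b$ changes sign at a mark on $b$. Pairing $\mathbf n$ with $P_b\mathbf n$ also gives $\mathbb Er_b\ge\langle P_b\rangle_{\Psi_t}$. By Lemma 2, for every subinterval $I$,

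$$\int_I\sum_{b\subset B_{10R}}\mathbb E\big[\Phi(q_b|1)+\Phi(\hat q_b|1)\big]dt\le C(K^2|I|+\beta).\tag{12}$$

**Densities.** Let $m_0,\dots,m_M$ be the averages of $\sigma$ over the windows of one chain, all at the same time. Write $\mathcal E=\mathcal E(10R)$ for the state at that time. Each anchor takes any given value with probability at most $C/R^2$, so (6) gives
$$\mathbb Em_l^2\le C\mathcal E/K^2+o(1)(1+\mathcal E).$$

For consecutive windows $A,A'$, expanding the square of the difference of their mean Pauli vectors gives
$$\langle(m_A-m_{A'})^2\rangle\le4\ell_0^{-2}+4\operatorname{Av}_{x\in A,y\in A'}\langle1-P_{xy}\rangle .$$
The path from $x$ to $y$ with one corner has length $O(\ell)$, and it uses a given bond with probability at most $C\ell/R^2$. Equations (4) and (5) therefore yield $\mathbb E(m_l-m_{l+1})^2\le C\mathcal E/M^2+o(1)$. Since
$$\max_lm_l^2\le\operatorname{Av}_lm_l^2+2\Big(\sum_lm_l^2\Big)^{1/2}\Big(\sum_l(m_l-m_{l+1})^2\Big)^{1/2},$$
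we obtain $\mathbb E\max_lm_l^2\le C\mathcal E/K+o(1)(1+\mathcal E)$.

Average over the interval of length $\sqrt{\ell_0}$ following a level. By Lemma 2, the mean of $\mathcal E$ there is at most $C\ln^2K+o(1)$. By (12) and $q\le C(1+\Phi(q|1))$, the expected number of marks on the boundary of a window during this interval is $o(\ell_0^2)$. Consequently all windows of the 18 chains have $|m|\le1/2$ at their own levels, except with probability $C\ln^2K/K+o(1)$.

**Potential along lines.** For a line $X_t$, stopped on leaving $B_{10R}$, the martingale decomposition of $\varphi(X_t)$ reads
$$\int\delta(X_t)dt=\varphi(X_{\rm start})-\varphi(X_{\rm end})+\text{martingale}+\int\Big(\xi^{-2}\varphi(X_t)-\sum_{y\sim X_t}(q_{X_ty}-1)g_{X_ty}\Big)dt .$$
Both $qg^2$ and $|q-1||g|$ are at most $C(g^2+\Phi(q|1))$. Each site carries exactly one line. By (3) and (12), over a duration $t\le2\tau$,

$$R^{-2}\sum_{\rm lines}\mathbb E\Big|\int\delta\Big|\le CK\sqrt t/R+o(1).\tag{13}$$

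This is bounded when $M\ge K$, and it is $o(1)$ for $t=t_0$.

**Links.** Windows overlap with probability $o(1)$. Fix a link and all windows except its upper one. If the lower window has $|m|\le1/2$, tag its particles, of which there are at least $\ell_0^2/4$. Kill a tagged line if it leaves the allowed square or violates condition 2.

A free line survives and ends in any given candidate upper window with probability at least $c\ell_0^2/\ell^2$. Here we use that the intermediate windows occupy only $o(\ell^2)$ sites.

For a family $\mathcal A$ of candidate windows, let $N_{\mathcal A}$ count the surviving lines that end in them. If $c_0$ is small, then
$$\mathbb E_{\rm free}e^{-N_{\mathcal A}}\le e^{-2Z|\mathcal A|}.$$
This holds for independent walks. Stirring can only lower the expectation: on a product $\prod v(x)$ with $v\geq0$, its generator differs from the independent one by nonpositive terms, proportional to $-(v(x)-v(y))^2$ for adjacent tagged pairs.

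Let $D$ be the number of candidate windows receiving fewer than $Z$ lines. Then $e^{ZD}\le\sum_{\mathcal A}e^{2Z|\mathcal A|-N_{\mathcal A}}$, so $\mathbb E_{\rm free}e^{ZD}\le2^{(\ell/\ell_0)^2}$.

Given the path, a line is tagged with probability at most $C\ell_0^2/R^2$. By (T1) and (12), the tagged lines have mean relative entropy at most $C\ell_0^2(K^2/M^2+o(1))$. The entropy inequality now gives
$$(\ell_0/\ell)^2\,\mathbb ED\le CK^2/M^2+o(1).$$
This bounds the probability that the chosen upper window is deficient. The same argument applies to holes.

The expected number of lines joining the two windows is at most $CZ$. By (13), the expected number that satisfy condition 1 but violate condition 3 is at most $CZ/\Lambda$. Outside a further event of probability $C/\Lambda$, there are therefore at most $\Lambda Z$ eligible lines, including at least $Z/2$ of each kind. The sampled wires then meet the 2-open condition except with probability $Ce^{-ca^2N}$.

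A wire has four neighbours at any time, and each is selected by a given link with conditional probability $O(N/Z)$. The expected adjacency time in the definition of soundness is thus $o(\tau)$, while $\varepsilon\tau\le C$.

**Nodes.** At an odd node, $U$ is determined by the past and the auxiliary choices. At an even node the same holds with time reversed. By (T1), (10) and (12), the node lines, stopped at distance $\ell$, have mean relative entropy at most
$$C_*\ell^{-2}(K^2t_0+\beta)=o(1).$$
By Pinsker's inequality their law is within $o(1)$ of free stirring. In particular, they are confined with probability $1-o(1)$.

By (10) and (13), $\chi\in\mathcal G$ with probability $1-o(1)$. This then holds under the free law as well. Lemma 3 gives (11) except with probability $CNe^{-cN}+o(1)$.

Summing over the $O(M)$ links and nodes, the failure probability is at most
$$C\Big(\frac{\ln^2K}K+\frac{K^2}M+\frac M\Lambda+MNe^{-ca^2N}\Big)+o(1).$$
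Our order of choices makes this smaller than $\eta_1$. ∎

### E. Currents on the network

Within a large finite range of levels, call a chain free if both of its end vertices are sound. Let the occupations of its wires and node lines vary, together with the marks $\chi\in\mathcal G$ of its nodes. Freeze everything else, including the auxiliary choices and the occupations at the outer ends of the node lines.

These variations do not change the network. By condition 2 and the rule on overlaps, a line is never a node line during a stretch in which it is eligible, nor a wire of two links at once. Changing $\chi$ alters neither the unlabelled node trajectories nor any line outside them. The eligible sets, the selection probabilities and soundness are therefore unchanged.

Particle conservation leaves one integer $j_e$ on each free chain $e$, oriented towards increasing $i$. Raising $j_e$ by one alternately adds and removes a particle on successive links. Conservation at the hubs fixes the divergence of the flow $j$.

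Separate from $W$ the potential on each free wire and its interaction with frozen lines. These give that wire a fugacity $z_l$ with $|\ln z_l|\le\Lambda+1$. A link carrying $k$ particles then has weight $e_k(z)$, the elementary symmetric polynomial. A node has the weight appearing in (11).

Under this product weight, generate the occupied subset of each link, and then each $\chi$, from $j$ and one independent uniform variable per link or node. Add these uniform variables to the frozen data. Restoring the rest of $W$, the conditional weight of a flow becomes

$$\mathsf w(j)\propto\prod_{\rm links}e_{k(j)}(z)\,\exp\Big[-\sum_v\mathcal V_v(j)\Big],\qquad|\mathcal V_v|\le CM/N.\tag{14}$$

Each $\mathcal V_v$ depends only on chains within bounded distance of the vertex $v$. It collects the errors in (11), the potential on node lines, the interactions between wires, and the interactions of node lines. The last are $O(MN\varepsilon t_0)=o(1)$.

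We also allow a particle to be created at the outer end of one hub and destroyed at the outer end of another. We use the first available sites in a fixed ordering. This changes the divergence by a source and a sink. Equation (14) still applies, with binomial factors between $1/C_*$ and $C_*$ at these two hubs.

For $aN\le k\le(1-a)N$,

$$\frac{e_k^2}{e_{k-1}e_{k+1}}\le\Big(1+\frac1k\Big)\Big(1+\frac{z_{\max}}{(N-k)z_{\min}}\Big).\tag{15}$$

To prove this, let $\pi_k(l)$ be the probability that wire $l$ is occupied under the weight $e_k$. Then $(k+1)e_{k+1}/e_k=\sum_lz_l(1-\pi_k(l))\ge(N-k)z_{\min}$. By Newton's inequalities the differences $\pi_k(l)-\pi_{k-1}(l)$ are nonnegative, and they sum to one. Hence $ke_k/e_{k-1}\le(k+1)e_{k+1}/e_k+z_{\max}$, which gives (15).

Identify a directed path $\gamma$ with its unit flow. Suppose that the vertices of $\gamma$ are 0-open in $j+\gamma'$, and those of $\gamma'$ are 0-open in $j+\gamma$. Factors in (14) that do not involve both paths cancel exactly from the following ratio, so

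$$\frac{\mathsf w(j+\gamma)\,\mathsf w(j+\gamma')}{\mathsf w(j)\,\mathsf w(j+\gamma+\gamma')}\le\exp\big(\vartheta\,\#\{i:|\gamma_i-\gamma'_i|\le C\}\big).\tag{16}$$

Here $\vartheta$ can be made arbitrarily small by increasing $N$. With sources there is one extra factor $C_*$.

### F. Random routes

Let $\mathbb I$ be an interval or the cycle $\mathbb Z_\nu$. Let $s:\mathbb I\to\mathbb Z$ be the integer part of a $\frac12$-Lipschitz function. Given a set of closed sites in $\mathbb I\times\mathbb Z$, let $s^+$ be the lowest integer 1-Lipschitz function $s^+\ge s$ whose graph avoids them, or $+\infty$ if none exists.

An index is *raised* if $s_i^+>s_i$. A *hill* is a component of the raised set. On a hill $I\ne\mathbb I$ we have $s^+-s\le2|I|$.

**Lemma 5.** *Suppose each finite set $S$ is entirely closed with probability at most $\eta^{|S|}$, where $\eta$ is small. Put $p=e\eta^{1/42}$. Then a given set $A$ of indices is entirely raised with probability at most $p^{|A|}$. For deterministic numbers $X_I\ge0$,*

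$$\mathbb E\exp\sum_{\text{hills }I}X_I\le\exp\sum_Ip^{|I|}(e^{X_I}-1).\tag{17}$$

*Proof.* The sites below $s^+$ are generated from those below $s$ by two moves: one step up into a closed site, or one step diagonally down. A raised index $i$ therefore has a self-avoiding sequence of such moves from a closed site on the graph of $s$ to $(i,s_i)$. If the sequence has $m$ sites, the slope bound on $s$ forces at least $m/3$ of them to be closed. There are at most $3^m$ sequences from each starting site.

Associate with each sequence the interval of radius $m$ about its start. By the Vitali covering argument, some disjoint family of these intervals has triples that cover $A$ and each meet $A$. In this family $\sum m\ge|A|/7$. Summing over families bounds the probability by
$$\eta^{|A|/42}\exp\Big(|A|\sum_{m\ge1}7m\,3^m\eta^{m/6}\Big)\le p^{|A|}.$$
For (17), expand the product of $1+(e^{X_I}-1)$ over hills. ∎

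We now choose a random *skeleton* $(u,s)$, following the dyadic construction of Ref. [14]. With independent $U_{m,l}$ uniform in $[-1,1]$, let
$$\phi(i)=c\sum_{0\le l<i}\sum_{m\ge0}2^{-m/4}U_{m,\lfloor l/2^m\rfloor},$$
where $c$ makes the slope at most $1/4$. Take two independent copies $\phi_1,\phi_2$. We use two kinds of skeleton.

- **Between two vertices.** To join $(0,y,0)$ to $(i_*,y',0)$, where $\nu/20\le i_*\le\nu/10$ and $|y'-y|\le i_*/4$, put $\bar\imath=\min(i,i_*-i)$. Set $u_i=\lfloor y+(y'-y)i/i_*+\phi_1(\bar\imath)\rfloor$ and $s_i=\lfloor\phi_2(\bar\imath)\rfloor$.
- **Around the torus.** Put $\bar\imath=\min(i,\nu-i)$. Set $u_i=\lfloor u_*+\phi_1(\bar\imath)\rfloor$ and $s_i=\lfloor s_*+\phi_2(\bar\imath)\rfloor$. The shifts $u_*,s_*$ are independent and uniform in $[0,\nu/10]$ and $[T/3\tau,2T/3\tau]$, with $T\gg\nu\tau$.

For two independent skeletons, define $X=\sum_ie^{-|u_i-u_i'|-|s_i-s_i'|}$. For small $\vartheta$,

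$$\mathbb Ee^{C\vartheta X}\le1+C\,\mathbb EX,\qquad \mathbb EX\le\begin{cases}C&\text{between two vertices,}\\C\tau/T&\text{around the torus.}\end{cases}\tag{18}$$

Indeed, condition on the variables used up to index $i$. Then $\phi(i+r)$ contains a fresh uniform term of width at least $cr^{3/4}$. On the first half of the skeleton, the term of $X$ at $i+r$ thus has conditional mean at most $Cr^{-3/2}$, which is summable. The second half contributes at most a constant times the first. Expanding the exponential as a product over indices proves the first bound. The factor $\tau/T$ comes from the uniform shifts.

A skeleton is turned into a route in two steps.

First, lift $u$ to $u^+$ over the bad columns. Do this in a strip of width $2\nu/3$, centred at $y$ or at $0$ respectively, treating columns outside it as good. Bad columns have bounded range of dependence and probability $o(1)$, so Lemma 5 applies. Discard the skeleton if some hill has length at least $\nu/40$. This has probability tending to zero as $L\to\infty$, and otherwise $u^+$ stays in the strip.

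Second, in the columns $(i,u_i^+)$, lift $s$ over the vertices that are not 0-open in the flow $j$. The route *succeeds* if neither lift raises an endpoint or, around the torus, if some index is unraised in the second lift. Let $\mathcal R(j)$ be the resulting unit flow. Set $\mathcal R(j)=0$ upon failure or discarding.

For two skeletons, put $d_i=|s_i-s_i'|$ if $|u_i^+-u_i'^+|\le C$, and $d_i=\infty$ otherwise. For $l=1,2$, form the hills of $s$ and of $s'$ using the vertices that are not $l$-open in $j$. Call a hill $I$ *active* if $\min_Id_i\le C+4|I|$. Define
$$F_l(j)=\exp\Big(\vartheta\,\#\{i:d_i\le C\}+C\sum_{\text{active }I}|I|\Big),$$
with $F_l=1$ if either skeleton is discarded. This quantity increases with the closed set. Hence $F_1(j)\le F_2(j+\gamma)$ for every directed path $\gamma$.

**Lemma 6.** *Let $\mathcal R,\mathcal R'$ be the routes of two independent skeletons. Sum over the pairs satisfying $\gamma=\mathcal R(j+\gamma')$ and $\gamma'=\mathcal R'(j+\gamma)$. Around the torus,*

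$$\sum_{\gamma,\gamma'}\frac{\mathsf w(j+\gamma)\,\mathsf w(j+\gamma')}{\mathsf w(j+\gamma+\gamma')}\le F_1(j)\,\mathsf w(j).\tag{19}$$

*Between two vertices the same holds for successful routes, with an extra factor $C_*$. Averaging over the disorder, the ground-state path, the network and the skeletons,*

$$\mathbb EF_2\le1+C\,\mathbb EX.\tag{20}$$

*Proof.* A vertex that is 1-open in $j$ is 0-open in $j+\gamma'$. Thus $\gamma$ lies between $s$ and its lift for $l=1$, and likewise for $\gamma'$. Let $r_i,r_i'$ be the lengths of the two hills at $i$, taken to be zero where there is none. If $d_i>C+2r_i+2r_i'$, the paths do not interact at $i$ in (16). Neither path then changes the status of a vertex that the other could use at $i$. Call the remaining indices contacts.

By minimality of lifts, the part of a route over a hill depends only on the vertices under that hill. If the hill is all of $\mathbb I$, the route and its success depend only on heights up to $2|\mathbb I|$ above $s$. Over a hill without contacts, the route is therefore determined by $j$. Over any other hill $I$ there are at most $C^{|I|}$ possibilities.

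At a contact, either $d_i\le C$ and there is no hill, or the longer hill is active. The shorter hill lies in the triple of the longer one. Combining this count with (16) proves (19).

For (20), first average over the path and the network. Separate the two families of hills by the Cauchy–Schwarz inequality, and apply Lemma 4 and (17). For small enough $\eta$, the result is at most $\exp(C\vartheta\sum_ie^{-d_i})$.

Next average over the disorder. If $d_i<\infty$, then either $|u_i-u_i'|\le C$, or $i$ lies in a hill $I$ of $u$ or $u'$ with $|u_i-u_i'|\le C+2|I|$. Apply the Cauchy–Schwarz inequality and (17) again, now with
$$X_I=C\vartheta\sum_{i\in I}\mathbf 1\{|u_i-u_i'|\le C+2|I|\}\,e^{-|s_i-s_i'|}.$$
Since $e^{X_I}-1\le X_Ie^{|I|}$, the result is at most $e^{C\vartheta X}$. Equation (18) completes the proof. ∎

### G. Condensate and stiffness

**Condensate.** Take two vertices $v,v'$ as in Sec. IV F. Given the frozen data, let $\mathcal Z_0$ be the total weight of flows without sources. Let $\mathcal Z_+$ be the weight with creation at $v$ and destruction at $v'$, and let $\mathcal Z_-$ be the weight with these reversed. Set $\mathcal Z_\pm=0$ when the insertions are not defined.

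Call a flow without sources *regular* if the skeleton average of $F_2$ is at most a large constant. Let $\pi$ be the conditional probability that the flow is regular and the route succeeds. By (18), (20) and Lemma 5, $\mathbb E\pi\ge1/2$ for large $L$.

Push the weight of regular flows forward along successful routes:
$$f(j)=\mathbb E_{\rm skeleton}\sum_{\gamma\neq0}\mathbf 1\{j-\gamma\text{ regular},\ \mathcal R(j-\gamma)=\gamma\}\,\mathsf w(j-\gamma).$$
Then $\sum f=\pi\mathcal Z_0$. In $\sum f^2/\mathsf w$, change variables to $j-\gamma-\gamma'$. This flow has the opposite sources, and it differs from a regular flow by one path. Equation (19) and the monotonicity of $F_l$ therefore give $\sum f^2/\mathsf w\le C_*\mathcal Z_-$. By the Cauchy–Schwarz inequality, $\pi^2\mathcal Z_0^2\le C_*\mathcal Z_+\mathcal Z_-$. Consequently

$$\mathbb E\,\frac{\mathcal Z_++\mathcal Z_-}{\mathcal Z_0}\ge\frac1{C_*}.\tag{21}$$

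Averaging over the frozen data cancels the denominator. The left side of (21) is thus at most the weight of paths with two insertions at time $-t_0$, located on node lines of the two hubs. Equation (10) holds for every mark configuration, and the auxiliary choices at these distant hubs are independent. It follows that
$$\frac1{C_*}\le C_*\ell^{-4}\sum_{x\in B_{10R}(v),\ y\in B_{10R}(v')}\mathbb E\,G(x,y).$$
Including translates, there are at least $c\nu^4$ admissible pairs $v,v'$, and the squares have bounded overlap. Hence $\mathbb En_0\ge(\nu\ell/L)^4/C_*$. Since $\nu\ell/L\to1/M$, the first bound of (a) follows.

**Stiffness.** Use routes around the torus. Let $f$ be the skeleton average of the image of $\mathsf w$ under $j\mapsto j+\mathcal R(j)$, now including failures and irregular flows. Then $f/\mathsf w$ has mean one. Equations (18)–(20) give
$$\mathbb E(f/\mathsf w-1)^2\le C\tau/T .$$

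A successful move increases $\mathcal W_T$ by exactly one. To check this, measure positions from the anchors. The offsets at each window cancel between wires and node lines, and those at the outer ends are frozen. The anchor displacements along the route add up to $L$.

Success has probability at least $1/2$, so
$$\frac14\le\big(\mathbb E[(f/\mathsf w-1)\mathcal W_T]\big)^2\le\frac{C\tau}T\,\mathbb E\operatorname{Var}\mathcal W_T .$$
Let $T\to\infty$ and use (2) with dominated convergence. We obtain $\mathbb E\Upsilon\ge c/\tau\ge c\lambda$, which completes (a).

**Stronger attraction.** For (b), define $\varphi$ on the whole torus. The empty lattice has energy zero. Since $g_b$ is sub-Gaussian, (1) and (4) give
$$0\ge\mathbb EE_0=\mathbb E\sum_b\Big(\langle h_b\rangle+\frac{\varepsilon-g_b^2}4(1-c_b)\Big)+o(\lambda)L^2 .$$
In particular, $\mathbb E\sum_b\langle1-P_b\rangle\le C\lambda L^2$. As in Lemma 1, replacing $g_b^2$ by $\lambda$ changes the expectation by at most
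$$o(\lambda)L^2+C\lambda L^2(\lambda\xi^2+1/\xi+\xi/L)^{1/2}.$$
This is $o(\lambda)L^2$ when $L\to\infty$ first. Since $\varepsilon-\lambda\ge(\alpha-1)\lambda$, we find $\mathbb E\operatorname{Av}_b(1-c_b)\to0$. By (6), also $\mathbb E\operatorname{Av}_Q(1-\langle m_Q^2\rangle)\to0$.

For $A_Q=\operatorname{Av}_{x\in Q}a_x$, the bound on the total spin of a cell gives $A_Q^\dagger A_Q\le(1-m_Q^2)/4+C/|Q|$. Convexity gives $n_0\le\operatorname{Av}_Q\langle A_Q^\dagger A_Q\rangle+C\xi/L$. This proves (b). ∎

## V. Conclusions

The disorder-induced superfluid of Ref. [2] exists in the thermodynamic limit. At weak disorder, a condensate of order one persists up to
$$|V|=2+\big(1+o(1)\big)\frac{\Delta^2\ln(1/\Delta)}{12\pi}.$$
The simulations of Ref. [2] were interpreted in terms of a slow power-law decay of the one-body density matrix. In the regime of part (a), its ground-state average does not decay to zero.

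The theorem concerns disorder averages at zero temperature and at the particle–hole symmetric chemical potential. We have not estimated $\Delta_\alpha$, and we make no claim about the simulated point $|V|=2.3$, $\Delta=3$. Part (b) shows that the condensate density becomes small beyond the threshold. Whether it vanishes exactly there remains open.
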